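\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{maincor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Sel}{{\rm Sel}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\hf}{\tfrac12}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Anticyclotomic $L$-functions along algebraic lines]
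{On the nonvanishing of anticyclotomic $L$-functions along algebraic lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a CM field of degree $2d$, anticyclotomic $\ell$-adic $L$-functions have $d$ variables.
We show that, under an irreducibility hypothesis, they remain nonzero on the line through
the powers of a single Hecke character. We treat the Bertolini--Darmon--Prasanna
$L$-values of elliptic curves over totally real fields, and conjugate self-dual cusp forms
on $\GL_n$ for every odd $n$. The CM type may be degenerate. The proof shows that vanishing
along the line would spread to a large group of tame twists, and then finds in that group
a twist with trivial Selmer group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a CM field with maximal totally real subfield $F$, set $d=[F:\bQ]$, and fix a
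CM type $\Phi$ of $M$. A Hecke character $\nu$ of $M$ is \emph{anticyclotomic} if it is
trivial on $\bA_F^\times$. Its component at $\sigma\in\Phi$ is then
$(z/\bar z)^{k_\sigma}$, and $(k_\sigma)\in\bZ^\Phi$ is the \emph{weight} of $\nu$.
Throughout, $\xi$ is an anticyclotomic character whose weight $k$ satisfies
\begin{equation}\tag{wt}
k_\sigma\geqslant 0\ \textrm{ for all $\sigma\in\Phi$},\qquad k\neq 0.
\end{equation}
Extend $k$ to all embeddings of $M$ by $k_{\bar\sigma}=-k_\sigma$. We call $\xi$
\emph{primitive} if $\sigma\mapsto k_\sigma$ does not factor through restriction to a
proper subfield of $M$.

Let $\ell$ be a prime which splits completely in $M$, and fix
$\imath:\bC\simeq\bC_\ell$. The $\ell$-adic avatar of $\xi$ cuts out a
$\bZ_\ell$-extension $M_\infty$ inside the anticyclotomic $\bZ_\ell^d$-extension of $M$,
and we set $\Gamma={\rm Gal}(M_\infty/M)$. For example, if $M=FK$ with $K$ imaginary
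quadratic and $\xi$ comes from $K$, then $M_\infty$ is the compositum of $F$ with the
anticyclotomic $\bZ_\ell$-extension of $K$.

For $F=\bQ$, Castella \cite{Cas} identifies the image of Howard's big Heegner points under
a Perrin-Riou map with the $\ell$-adic $L$-function of Bertolini--Darmon--Prasanna
\cite{BDP}. His comparison of big Heegner points with Heegner cycles then depends on
knowing that this function is not zero. That is a theorem of Hsieh \cite{Hs}, in the line of
earlier work of Greenberg \cite{Gr}, Rohrlich \cite{Ro}, Cornut--Vatsal \cite{CV} and Hida
\cite{Hi}. For $d>1$ the results of \cite{CV,Hi,Hs} concern the whole tower, or the whole
tower above a prime of $F$ (see also \cite{BH}). They allow the function to vanish
identically on the characters of $\Gamma$. Our first purpose is to show that it does not.

\begin{thmA}
Let $E/F$ be a modular elliptic curve without complex multiplication, with root number
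$\epsilon(E/M)=(-1)^d$. Assume that $k_\sigma>0$ for all $\sigma\in\Phi$, and that one of
the following holds:
\begin{itemize}
\item $\xi$ is primitive;
\item the $d$ conjugates of $E$ are pairwise non-isogenous over $\overline{\bQ}$.
\end{itemize}
Then $L(E/M,\nu,1)\neq 0$ for all but finitely many anticyclotomic characters $\nu$ of
positive weight whose $\ell$-adic avatar factors through $\Gamma$.
\end{thmA}

The sign condition holds under the Heegner hypothesis that the bad primes of $E$ split in
$M$. If it fails, all these values vanish. The reduction of $E$ above $\ell$ is arbitrary.

Our second purpose is to prove such a statement in higher rank. Let $\Pi$ be a cuspidal
automorphic representation of $\GL_n(\bA_M)$ with $\Pi^c\simeq\Pi^\vee$. We say that $\Pi$
is \emph{dominant} if its parameter at each $\sigma\in\Phi$ is
$\bigoplus_i(z/\bar z)^{m_{\sigma,i}}$ with
\begin{equation}\tag{dom}
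m_{\sigma,1}>\dots>m_{\sigma,n}>0,\qquad m_{\sigma,i}\in\hf+\bZ.
\end{equation}
Any regular algebraic conjugate self-dual cuspidal representation has dominant twists. For
a prime $p$, let $V_\Pi$ be the $p$-adic representation of $G_M$ with
$L(V_\Pi,s)=L(\Pi,s+\hf)$. We need one auxiliary odd prime $p$, split completely in $M$,
such that:
\begin{gather}
\textrm{$\Pi$ is unramified and ordinary above $p$, and $\xi$ is unramified above $p$;}
\tag{ord}\\
\textrm{the residual representation of $V_\Pi$ is absolutely irreducible;}\tag{res}\\
\textrm{$\Ind_M^\bQ V_{\Pi\otimes\xi^j\eta}$ is absolutely irreducible for all $j\gg0$ and
all $\eta$ of finite order.}\tag{irr}
\end{gather}
Some condition like (irr) is needed, since a reducible induced representation can have two
summands of sign $-1$.

\begin{thmB}
Let $n$ be odd and $\Pi$ dominant, and assume that {\rm (ord)}, {\rm (res)} and {\rm (irr)}
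hold for some $p$.
\begin{enumerate}
\item[(i)] We have $L(\Pi\otimes\xi^j,\hf)\neq0$ for all but finitely many $j\geqslant0$
with $\epsilon(\Pi\otimes\xi^j)=+1$.
\item[(ii)] If $\epsilon(\Pi)=+1$, then $L(\Pi\otimes\nu,\hf)\neq0$ for all but finitely
many $\nu$ of weight $\geqslant0$ whose $\ell$-adic avatar factors through $\Gamma$. In
particular, this holds for all but finitely many finite order characters of $\Gamma$.
\end{enumerate}
\end{thmB}

\begin{maincor}
Let $\Phi$ be a primitive CM type, and let $\lambda$ be a Hecke character of $M$ with
$\lambda^c=\lambda^{-1}$ and $\lambda_\sigma(z)=z/|z|$ for $\sigma\in\Phi$. Let $E/F$ be a
modular elliptic curve without complex multiplication, and let $m\geqslant 0$. Then the
central value of
\[
L({\rm Sym}^{2m}E/M\otimes\lambda^{2j+1},s)
\]
is nonzero for all but finitely many $j\geqslant 0$ for which the root number is $+1$.
\end{maincor}

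The case $m=0$, $d=1$ is Greenberg's theorem \cite{Gr}. In general, Theorem~B concerns a
one-parameter family of $L$-functions of degree $2dn$ over $\bQ$, with $d$ and $n$
arbitrarily large. Both theorems rest on the following principle, which needs no hypothesis
on Galois representations.

\begin{thmC}[Theorem~\ref{thm:spread}]
Let $\Pi$ be dominant and come from a definite unitary group, and let $\xi$ be clean
{\rm(}see {\rm\S\ref{sec:Lp})}. If $L(\Pi\otimes\xi^j,\hf)=0$ for all $j\geqslant0$, then the
same is true of $\Pi\otimes\eta_1\cdots\eta_t$ whenever each $\eta_i$ is a finite order
character factoring through an $\ell_i$-adic avatar of $\xi$, for arbitrary primes $\ell_i$
split completely in $M$.
\end{thmC}

Let us describe the proofs. The values $L(\Pi\otimes\xi^j,\hf)$ are interpolated at
\emph{every} split prime $\ell$. If they all vanish, then so do all the branches of all
these $\ell$-adic $L$-functions along $\xi$, and this is Theorem~C. We use it at primes
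$\ell\equiv1\pmod{p^N}$, where the reduction of $\xi$ modulo $\ell$ supplies tame characters
of $p$-power order. In Section~\ref{sec:Sel} we show that these special twists suffice to
lower the $p$-adic Selmer rank to $0$ or $1$. A parity argument gives rank $0$. This
contradicts the theorem that a central zero forces a nonzero Selmer group, due to
Skinner--Urban \cite{SU} over $\bQ$ and to Wan \cite{Wan} over totally real fields. Wan's
theorem is the deepest input to Theorems A and B. We cite its arXiv version, and state the
case we use as Theorem~\ref{thm:Wan}.

The measures of Section~\ref{sec:Lp} come from the method of Katz \cite{Ka} and the doubling
integral, as in \cite{EHLS}. We include a construction because we must allow arbitrary
ramification at $\ell$. Lowering Selmer ranks by twisting is an idea of Mazur--Rubin
\cite{MR2}. The device of making a tame height pairing nondegenerate through the choice of a
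Frobenius element appears in the work on the $p$-converse theorem described in
\cite[\S3.5]{Notes}.

We prove nothing about central derivatives. In particular, for $d>1$ Theorem~A does not give
the nontriviality of Heegner points over $M_\infty$. We also leave aside even $n>2$, where
our parity argument does not apply.

\medskip
\noindent\emph{Some notation.} We view $M$ inside $\overline{\bQ}\subset\bC$, write $c$ for
complex conjugation, and write $\varepsilon$ for the quadratic character of $M/F$.
Automorphic $L$-functions have their center at $\hf$, and $\Pi\nu$ stands for
$\Pi\otimes\nu$. Dominant representations are tempered, and their Galois representations are
pure of weight $-1$ and satisfy local-global compatibility \cite{Car}.

\section{Anticyclotomic $\ell$-adic $L$-functions}\label{sec:Lp}

In this section we interpolate the central values of a dominant $\Pi$ and prove Theorem~C.
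The parity of $n$ is arbitrary.

\subsection{Characters and root numbers}

Let $U$ be the norm one torus of $M/F$. By means of $z\mapsto z/\bar z$, we regard
anticyclotomic characters as characters of $U(F)\backslash U(\bA_F)$. Such a character is
\emph{clean} (resp. \emph{$\ell$-clean}) if it is trivial on the maximal compact subgroup of
$U(F_v)$ for every finite $v$ (resp. every finite $v\nmid\ell$). Every anticyclotomic
character has a clean power.

Fix $\ell$ split completely in $M$, and identify $\bC$ with $\bC_\ell$ by $\imath$. The
embeddings in $\Phi$ then give $U(F_\ell)=(\bQ_\ell^\times)^\Phi$. The \emph{avatar} of a
character $\nu$ of weight $(w_\sigma)$ is
\[
\widehat\nu(u)=\nu(u)\prod_{\sigma\in\Phi}u_\sigma^{w_\sigma},\qquad u\in U(\bA_{F,f}),
\]
where $(u_\sigma)$ is the $\ell$-component of $u$. If $\nu$ is $\ell$-clean, then
$\widehat\nu$ is a character of the compact group $C_\ell$, the quotient of $U(\bA_{F,f})$
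by $U(F)$ and by the maximal compact subgroups away from $\ell$. We also view avatars as
characters of $G_M$.

\begin{lem}\label{lem:sign}
Let $\Pi$ be dominant and let $\nu$ be anticyclotomic of weight $\geqslant 0$.
\begin{enumerate}
\item[(i)] If $\nu_v=1$ at all finite places $v$ of $F$ not split in $M$, then
$\epsilon(\Pi\nu)=\epsilon(\Pi)$.
\item[(ii)] Suppose that this condition fails at exactly one place $\mathfrak q$, that
$\mathfrak q$ is odd and inert, that $\Pi_{\mathfrak q}$ is unramified, and that
$\nu_{\mathfrak q}$ has conductor $\mathfrak q$. Then
$\epsilon(\Pi\nu)=(-1)^n\epsilon(\Pi)$.
\end{enumerate}
\end{lem}

\begin{proof}
Compute local root numbers with an additive character of $\bA_M/(M+\bA_F)$. The two places
above a split place contribute $1$. The root number of $(z/\bar z)^m$, for $m\in\hf+\bZ$,
depends only on the sign of $m$ \cite[Prop.~2.1]{GGP2}. This gives (i).

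For (ii), we may compute the ratio of the two root numbers at $\mathfrak q$ with an additive
character of level zero. It equals $\omega(\varpi_{\mathfrak q})\epsilon(\nu_{\mathfrak q})^n$,
where $\omega$ is the central character of $\Pi$. Now $\epsilon(\nu_{\mathfrak q})=1$ by
\cite[Prop.~5.2]{GGP1}. Also $\omega|_{\bA_F^\times}$ is $1$ or $\varepsilon$, and by (dom)
it is $\varepsilon^n$.
\end{proof}

\subsection{CM values}

For $\tau\in M$ with $\bar\tau=-\tau$ and ${\rm Im}\,\sigma(\tau)>0$ for all $\sigma\in\Phi$,
set
\[
\varsigma_\tau=\begin{pmatrix}1/2&\tau\\-1/(2\tau)&1\end{pmatrix}\in\SL_2(M).
\]
Through $\Phi$ we view this as an element of $\SL_2(\bQ_\ell)^\Phi=\SL_2(F_\ell)$.

Let $g$ be a nearly holomorphic form of weight $w\in\bZ^\Phi$ on a congruence subgroup of
$\SL_2(F)$. It is a polynomial in the $(\bar z_\sigma-z_\sigma)^{-1}$, and we write $g^0$ for
the $q$-expansion of its constant term. Set $g[\tau]=(g|_w\gamma^{-1})(\tau)$, where
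$\gamma\in\SL_2(F)$ is sufficiently close to $\varsigma_\tau$ at $\ell$ and to $1$ at the
other finite places.

\begin{lem}[Katz]\label{lem:Katz}
There is $\omega\in(\bC^\times)^\Phi$, independent of $\tau$, with the following property.
Let $(g_w)$ be a finite family of nearly holomorphic forms of weights $w$, whose
$q$-expansions have $\ell$-integral exponents. Then $|\sum_w\omega^wg_w[\tau]|_\ell$ is at
most the supremum of the $\ell$-adic absolute values of the coefficients of $\sum_wg_w^0$.
\end{lem}

\begin{proof}
The hypothesis says that the level at $\ell$ is $\Gamma_1(\ell^m)$ for some $m$. The vector
$\gamma^{-1}\binom{\tau}{1}$ is close to $\binom01$ at the places above $\ell$ induced by
$\Phi$, and its second entry is close to $0$ at their conjugates. Hence the point
$\gamma^{-1}\tau$ is an ordinary CM abelian variety $\bC^\Phi/\mathfrak a$, whose level
structure at $\ell$ is the trivialization of its formal group given by $1\in M$. As $\tau$
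varies, these varieties are isogenous compatibly with the trivializations and with $dz$, so
they have the same periods.

The unit root splitting turns $g_w$ into a function on the Igusa tower with $q$-expansion
$g_w^0$. At an ordinary CM point this splitting agrees with the Hodge splitting. So the value
of the function at our point is $\omega^wg_w[\tau]$, where $\omega$ is the ratio of the
$\ell$-adic and complex periods. The bound is now the $q$-expansion principle. For these
facts see \cite[\S\S1.9--1.12, 2.4, 2.6, 5.1]{Ka}.
\end{proof}

\subsection{An Eisenstein measure}

Fix a Hecke character $\chi$ of $M$ with $\chi|_{\bA_F^\times}=\varepsilon^n$ and
$\chi_\sigma(z)=(z/|z|)^n$ for $\sigma\in\Phi$. We say that $\Pi$ \emph{comes from a definite
unitary group} if $\Pi\chi^{-1}$ is the base change of a tempered automorphic representation
$\pi$ of a totally definite unitary group $G/F$ which is quasi-split at all finite places.
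This is automatic for odd $n$ \cite{Mok,KMSW}, and we assume it for the rest of the section.
The highest weight of $\pi_\sigma$ has last entry $m_{\sigma,n}-\hf$, so (dom) says that
each $\pi_\sigma$ is a polynomial representation.

Write $G=\{g:g^*Jg=J\}$ with $J$ diagonal and totally positive. Let $\tau$ be as above, and
set
\[
Z=\tau J,\qquad r=-(2Z)^{-1},\qquad
\varsigma=\begin{pmatrix}1/2&Z\\ r&1\end{pmatrix}\in\SL_2(M)^n\subset\GL_{2n}(M).
\]
Let $H$ be the unitary group of $\mathsf w=\mat0{-1}10$, and put $\mathsf n(b)=\mat1b01$. The
doubling embedding $\iota:G\times G\to H$ is given by
\begin{equation}\label{eq:iota}
\iota(g_1,g_2)\,\varsigma=\varsigma\,{\rm diag}(r^{-1}g_2r,\;g_1).
\end{equation}
Through $\Phi$ we have $H(F\otimes\bC)=\GL_{2n}(\bC)^\Phi$ and
$H(F_\ell)=\GL_{2n}(\bQ_\ell)^\Phi$, and we view $\varsigma$ in both groups.

Let $I$ be the representation of $H(\bA_F)$ unitarily induced from the character
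$\chi\circ\det$ of the Siegel parabolic. For $f\in I$, let $\mathcal E(h,f)$ be the value at
$s=0$ of the Siegel Eisenstein series, which is holomorphic there \cite{Tan}. We use the
following sections.
\begin{itemize}
\item At infinity, $f_\infty\mat abce=\prod_\sigma\det\mat abce^n\det(cZ+e)^{-n}$. For
$X\in M_n(\bC)^\Phi$ put $u(X)=\varsigma\mathsf n(X)\varsigma^{-1}$, and identify $X$ with
the linear function $T\mapsto\sum_\sigma\tr(X_\sigma T_\sigma)$. A polynomial $P$ on
$M_n(\bC)^\Phi$ then acts on $f_\infty$ through the abelian Lie algebra of the $u(X)$.
\item At $\ell$, let $\cX=\GL_n(\bZ_\ell)^\Phi$, a compact open subset of the space
$M_n(\bQ_\ell)^\Phi$ of Hermitian matrices over $F_\ell$. For a locally constant function
$\phi$ on $\cX$, extended by zero, let $f^\phi$ be supported on the big cell with
\[
f^\phi(\mathsf w\,\mathsf n(b))=\widehat\phi(b):=\int\phi(T)\psi_\ell(\tr\,Tb)\,dT.
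\]
Here $\psi$ is the standard additive character of $\bA_F/F$.
\end{itemize}
The products $Q=P\phi$ span the space of locally polynomial functions on $\cX$. We set
$f_Q=Pf_\infty\otimes\varsigma f^\phi$, and extend this linearly. Put
$\Omega=\omega^2/(2\pi i)\in(\bC^\times)^\Phi$.

\begin{prop}\label{prop:measure}
For every section $f'$ away from $\ell\infty$ there is a bounded $\bC_\ell$-valued measure
$\mu_{f'}$ on $\cX$ such that
\[
\int_\cX Q\,d\mu_{f'}=\Omega^e\,\mathcal E(1,f_Q\otimes f')
\]
whenever $Q$ is locally a homogeneous polynomial of multidegree $e\in\bZ^\Phi$.
\end{prop}

\begin{proof}
The series $\mathcal E(h,f_\infty\otimes f^\phi\otimes f')$ corresponds to a holomorphic
Hermitian modular form $\mathcal E_\phi$ of weight $n$. For $\phi=1$ write it as
$\sum_Ta(T)q^T$. Since $\mathsf n(b)$ acts on $f^\phi$ by multiplying $\phi$ by
$\psi_\ell(\tr\,Tb)$, finite Fourier analysis shows that $a(T)=0$ for $T\notin\cX$, and that
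\[
\mathcal E_\phi=\sum_T\phi(T)a(T)q^T.
\]
The $a(T)$ are $\ell$-adically bounded. Indeed, $I$ is a sum of coherent and incoherent
constituents \cite{KS}. The Eisenstein series vanishes on the incoherent ones, and is a
theta integral on the coherent ones \cite{Tan,Ich}. So $\sum a(T)q^T$ is a finite linear
combination of theta series of totally definite Hermitian spaces, and its coefficients lie
in a finitely generated subgroup of $\bC$.

Now restrict to $\SL_2^n\subset H$. For $h=\mat abce\in\SL_2(F_\infty)^n$, consider the
diagonal matrices $z=hZ$, $t=cZ+e$ and $\varrho=(\bar z-z)^{-1}$. A direct calculation gives
\[
h\varsigma=\mathsf n(z)\begin{pmatrix}1&0\\ \varrho&1\end{pmatrix}
\begin{pmatrix}t^{-1}&0\\0&t\end{pmatrix}.
\]
With $Y=t^{-1}Xt^{-1}$, the Taylor series in $X$ of
$\mathcal E(hu(X),f_\infty\otimes f^\phi\otimes f')$ is therefore
\[
\prod_\sigma\det(t)^{-n}\det(1+\varrho Y)^{-n}\cdot
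\mathcal E_\phi\bigl(z+Y(1+\varrho Y)^{-1}\bigr).
\]
Let $P$ be a monomial of multidegree $e$. By this formula, the restriction to $\SL_2^n$ of
$\mathcal E(\cdot,Pf_\infty\otimes f^\phi\otimes f')$ is a nearly holomorphic form in each of
the $n$ variables, and its $n$ weights at $\sigma$ add up to $n^2+2e_\sigma$. Setting
$\varrho=0$, we see that its constant term is
\[
(2\pi i)^{\sum e_\sigma}\sum_TP(T)\phi(T)a(T)\,q_1^{T_{11}}\cdots q_n^{T_{nn}}.
\]
These exponents are $\ell$-integral. By strong approximation, applying $g\mapsto g[Z_{ii}]$
in the $i$-th variable for every $i$ gives $\mathcal E(1,f_{P\phi}\otimes f')$.

We now apply Lemma~\ref{lem:Katz} in each variable, to finite linear combinations of such
forms. It shows that the linear form on locally polynomial functions defined by the right
hand side of the statement is bounded by a constant times $\sup_\cX|Q|_\ell$. Hence it
extends to a measure.
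\end{proof}

\subsection{Interpolation and propagation}

\begin{prop}\label{prop:interp}
Let $\nu_0$ be $\ell$-clean of weight $\geqslant0$. There are a bounded measure
$\mathscr L$ on $C_\ell$ and constants $c(\nu)\in\bC$, with $c(\nu_0)\neq0$, such that
\[
\int_{C_\ell}\widehat\nu\,d\mathscr L=c(\nu)\,L(\Pi\nu,\hf)
\]
for all $\ell$-clean $\nu$ of weight $\geqslant0$.
\end{prop}

\begin{proof}
For such a $\nu$, of weight $w$, the function $D_\nu(T)=\widehat\nu_\ell(\det T)$ on $\cX$ is
locally polynomial, of multidegree $nw$. Fix factorizable $\varphi_1,\varphi_2\in\pi$, a
factorizable $f'$, and $Q=P\phi$ with $P$ homogeneous of multidegree $e$. Consider
\[
\mathcal Z(\nu)=\iint_{[G]\times[G]}\mathcal E\bigl(\iota(g_1,g_2),f_{D_\nu Q}\otimes f'\bigr)
\varphi_1(g_1)\overline{\varphi_2(g_2)}\,\nu\Bigl(\frac{\det g_1}{\det g_2}\Bigr)
\chi^{-1}(\det g_2)\,dg_1dg_2.
\]

We first interpolate $\mathcal Z(\nu)$. Let $\mathcal K=\mathcal K_\ell\mathcal K^\ell$ be a
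small compact open subgroup of $G(\bA_{F,f})$, chosen independently of $\nu$. By weak
approximation, $G(\bA_F)=\bigsqcup_iG(F)x_iG(F_\infty)\mathcal K$ with $x_i$ trivial at
$\ell\infty$. By \eqref{eq:iota}, a pair $(g_1,g_2)$ of elements of
$G(F_\infty)\mathcal K_\ell$ acts on $f_Q$ by a fixed character times the substitution
$T\mapsto g_1^{-1}Tr^{-1}g_2r$. The archimedean components act on $P$, and the $\ell$-adic
components on $\phi$. This substitution multiplies $D_\nu$ by $\nu(\det g_2/\det g_1)$,
which cancels the corresponding factor in the integrand.

Integrating over $(G(F_\infty)\mathcal K)^2$ therefore replaces $Q$ by locally polynomial
functions $Q_{ij}$ of multidegree $e$ which do not depend on $\nu$. By
Proposition~\ref{prop:measure},
\[
\Omega^{e+nw}\mathcal Z(\nu)=\sum_{i,j}\widehat\nu\Bigl(\frac{\det x_i}{\det x_j}\Bigr)
\int_\cX\widehat\nu_\ell(\det T)\,Q_{ij}(T)\,d\mu_{\iota(x_i,x_j)f'}(T).
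\]
The right hand side is the integral of $\widehat\nu$ against a bounded measure $\mathscr L$
on $C_\ell$.

On the other hand, the doubling method \cite{GPR,Li} gives
\[
\mathcal Z(\nu)=b\cdot L^S(\Pi\nu,\hf)\prod_{v\in S}\mathcal Z_v,\qquad
\mathcal Z_v=\int_{G(F_v)}f_v(\iota(g,1))\langle\pi_v(g)\varphi_{1,v},\varphi_{2,v}\rangle
\nu_v(\det g)\,dg.
\]
Here $S$ is a large finite set of places and $b\neq0$ is a constant. Since $\pi$ is tempered,
the integrals $\mathcal Z_v$ converge \cite[Lem.~7.2]{Ya}, and the omitted Euler factors are
finite and nonzero. It remains to choose the data so that all $\mathcal Z_v\neq0$ for
$\nu=\nu_0$.

For finite $v\nmid\ell$, take $\varphi_{1,v}=\varphi_{2,v}$, and let $g\mapsto
f_v(\iota(g,1))$ be the characteristic function of a small compact open subgroup.

For $\sigma\in\Phi$, Cauchy's identity for the Schur functions $s_\mu$ gives
\[
f_\sigma(\iota(g,1)u(X))=\det(1+g^{-1}rX)^{-n}=\sum_\mu s_\mu(1_n)\,s_\mu(-g^{-1}rX).
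\]
As $\pi_\sigma$ is polynomial, Schur orthogonality shows that $\mathcal Z_\sigma$ is the value
at $X=0$ of
\[
P_\sigma(\partial)\det(\partial)^{w_\sigma}\bigl[\det(-rX)^{w_\sigma}
\langle\pi_\sigma(-rX)\varphi_{1,\sigma},\varphi_{2,\sigma}\rangle\bigr].
\]
The operator $\det(\partial)^{w_\sigma}\det(X)^{w_\sigma}$ is positive definite for the
Fischer inner product on polynomials, hence injective. So $\mathcal Z_\sigma\neq0$ for a
suitable homogeneous $P_\sigma$.

For $v\mid\ell$, let $\tilde v$ be the place of $M$ above $v$ given by $\Phi$. The matrix
$\iota(g,1)\varsigma$ has bottom row $(r,g)$. So up to a nonzero constant
\[
f^{\phi'}(\iota(g,1)\varsigma)=\chi_{\tilde v}(\det g)|\det g|^{n/2}\,\widehat{\phi'}(r^{-1}g),
\qquad \phi'=\phi_v\cdot(\nu_v\circ\det).
\]
Thus $\mathcal Z_v$ is a Godement--Jacquet integral for $(\Pi\nu)_{\tilde v}$ at $s=\hf$. By
the local functional equation \cite{GJ}, its product with the $\gamma$-factor is the integral
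of a translate of $\phi'$ against a matrix coefficient of the dual representation. The
$\gamma$-factor is finite, by temperedness. The last integral is nonzero for $\phi_v$ of
small support and suitable $\varphi_{1,v},\varphi_{2,v}$.
\end{proof}

\begin{thm}\label{thm:spread}
Let $\xi$ be clean, and suppose that $L(\Pi\xi^j,\hf)=0$ for all $j\geqslant0$. For
$i=1,\dots,t$ let $\ell_i$ split completely in $M$, and let $\eta_i$ be a finite order
character factoring through the avatar of $\xi$ for some $\bC\simeq\bC_{\ell_i}$. Then
$L(\Pi\eta_1\cdots\eta_t\xi^j,\hf)=0$ for all $j\geqslant0$.
\end{thm}

\begin{proof}
The twist $\Pi\eta_1$ is again dominant and comes from $G$, so by induction we may take
$t=1$. Write $\ell=\ell_1$, fix $j_0\geqslant0$, and let $\mathscr L$ be the measure of
Proposition~\ref{prop:interp} for $\nu_0=\eta_1\xi^{j_0}$. Its pushforward under
$\widehat\xi$ is a measure on a compact subset of $\bC_\ell$, and by hypothesis it kills all
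the monomials $z^j$. Polynomials are dense in the continuous functions on such a set, so the
pushforward is zero. Since $\widehat\nu_0$ factors through $\widehat\xi$, we get
$c(\nu_0)L(\Pi\nu_0,\hf)=0$.
\end{proof}

\section{Selmer groups of tame twists}\label{sec:Sel}

In this section $\xi$ is clean, and $p$ is an odd prime split completely in $M$. We show that
the twists allowed in Theorem~\ref{thm:spread} are enough to bring a Selmer rank down to at
most one.

\subsection{Preparations}

Our coefficient field $L$ is a finite extension of $\bQ_p$, enlarged when necessary, with
ring of integers $\cO$ and uniformizer $\varpi$. Let $V=V_\Pi$ with $\Pi$ dominant. Then
$V^c\simeq V^*(1)$. By purity, $H^0(M_w,V)=H^2(M_w,V)=0$ for all finite $w$, and so
$H^1(M_w,V)=0$ for $w\nmid p$.

By (dom), the places above $p$ form two conjugate sets $\Sigma_p$ and $\overline\Sigma_p$,
with ${\rm Fil}^0\mathbf D_{\rm dR}(V)=0$ on $\Sigma_p$ and
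${\rm Fil}^0\mathbf D_{\rm dR}(V)=\mathbf D_{\rm dR}(V)$ on $\overline\Sigma_p$. Hence the
Bloch--Kato Selmer group is
\[
\Sel(V)=\ker\Bigl(H^1(G_{M,\Sigma},V)\longrightarrow\bigoplus_{w\in\overline\Sigma_p}H^1(M_w,V)\Bigr),
\]
for any finite $c$-stable set $\Sigma$ containing the ramified places and those above $p$.
We write $r(V)$ for its dimension.

Fix a Galois number field $B$ containing $M$ and the values of $\xi$ on ideals. Let $\cT$ be
the group generated by the characters of $G_M$ which
\begin{itemize}
\item have $p$-power order and are trivial on the decomposition groups above $p$, and
\item factor through an $\ell$-adic avatar of $\xi$, for some $\ell\neq p$ split completely
in $B$.
\end{itemize}
Let $B_\infty$ be obtained from $B$ by adjoining all $p$-power roots of all its elements. We
shall use the following condition on $V$:
\begin{equation}\tag{$*$}
\textrm{some $g\in G_{B_\infty}$ has no root of unity among its eigenvalues on $\Ind_M^\bQ V$.}
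\end{equation}
It is unchanged, with the same $g$, when $V$ is twisted by a finite order character.

\begin{lem}\label{lem:star}
There is $g\in G_{B_\infty}$ such that, for every $\Pi$, the representation $V_{\Pi\xi^j}$
satisfies $(*)$ with this $g$ for all $j\gg0$.
\end{lem}

\begin{proof}
Let $\xi_p$ be the $p$-adic avatar of $\xi$. The group ${\rm Gal}(B(\mu_{p^\infty})/B)$ acts
on the abelian group ${\rm Gal}(B_\infty/B(\mu_{p^\infty}))$ by the cyclotomic character. So
every character of ${\rm Gal}(B_\infty/B)$ has a power which factors through
$B(\mu_{p^\infty})$, and thus has the same Hodge--Tate weight at all places. The weights of
$\xi_p$ are the $\pm k_\sigma$, which are not all equal. Hence $\xi_p$ and its conjugates
have infinite image on $G_{B_\infty}$.

Choose $g\in G_{B_\infty}$ at which each of these finitely many characters takes a value of
infinite order. The eigenvalues in question have the form $\alpha\beta^j$, with $\beta$ of
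infinite order. Each is a root of unity for at most one $j$.
\end{proof}

\subsection{Lowering the rank}

\begin{prop}\label{prop:lower}
Let $V_1,\dots,V_t$ be attached to dominant representations, and satisfy $(*)$ with a common
$g$. Assume that $\Ind_M^\bQ(V_i\otimes\eta)$ is absolutely irreducible for all $i$ and all
$\eta\in\cT$. Then there is $\eta\in\cT$ with $r(V_i\otimes\eta)\leqslant1$ for all $i$.
\end{prop}

\begin{proof}
After twisting, we may assume that $\rho=\sum_ir(V_i)$ is minimal among all twists by $\cT$.
Suppose that $V=V_1$ has $r(V)\geqslant2$, and set $W=\Ind_M^\bQ V$.

Choose two independent classes in $\Sel(V)$. Let $x$ be a cocycle on $G_{M,\Sigma}$
representing the first. Let $y$ be a $V^*(1)$-valued cocycle representing the conjugate of
the second. Then $x$ is locally trivial outside $\Sigma_p$, and $y$ is locally trivial
outside $\overline\Sigma_p$. So the class of $x\cup y$ in $H^2(G_{M,\Sigma},L(1))$ is locally
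trivial everywhere, and hence $x\cup y=du$ for a cochain $u$. Fix a basis of $\bZ_p(1)$. For
$\gamma\in G_M$ without the eigenvalue $1$ on $V$, put
\[
\beta(\gamma)=\langle(\gamma-1)^{-1}x(\gamma),y(\gamma)\rangle-u(\gamma)\in L.
\]
Let $s$ run over representatives of $G_\bQ/G_M$. Write $k_s$ for the weight of $\xi$ at the
embedding $s|_M$, and $\epsilon_p$ for the cyclotomic character. We claim that
\begin{equation}\label{eq:claim}
\sum_sk_s\,\epsilon_p(s)\,\beta(s^{-1}gs)=0
\end{equation}
for every $g\in G_{B_\infty}$ which satisfies $(*)$ for all the $V_i$. We prove this in
Steps 1--3, and contradict it in Step 4.

\smallskip
\emph{Step 1: a tame character.} Let $N\geqslant1$. By Chebotarev's theorem there is a prime
$\ell$, split completely in $B$ and prime to $\Sigma$, and a place $\mathfrak L\mid\ell$ of
$\overline{\bQ}$ whose arithmetic Frobenius ${\rm Fr}$ is as close to $g$ as we wish. Since
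$g$ fixes $B_\infty$, we may assume that $\ell\equiv1\pmod{p^N}$, and that $\xi(w)$ is a
$p^N$-th power modulo $\mathfrak L$ for all $w\in\Sigma$.

The $\mathfrak L$-adic avatar of $\xi$ has values in $\bZ_\ell^\times$. Reduce it modulo
$\ell$ and raise it to the power $(\ell-1)/p^N$. This gives
\[
\kappa:G_M\longrightarrow\mu_{p^N}(\mathbf F_\ell)\simeq\bZ/p^N\bZ,
\]
where the isomorphism comes from $\mathfrak L$ and the basis of $\bZ_p(1)$. The map $\kappa$
is unramified outside $\ell$ and vanishes on the decomposition groups at $\Sigma$. So every
character which factors through $\kappa$ lies in $\cT$.

The places of $M$ above $\ell$ are induced by the $s^{-1}\mathfrak L$, and have Frobenius
elements $s^{-1}{\rm Fr}\,s$. On the inertia group at $s^{-1}\mathfrak L$ we have
\begin{equation}\label{eq:inertia}
\kappa=\pm k_s\,\epsilon_p(s)\,t_s,
\end{equation}
where $t_s$ is the tame character with values in $\mu_{p^N}(\overline{\bQ})$, and the sign
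does not depend on $s$. The factor $\epsilon_p(s)$ compares reduction modulo $\mathfrak L$
with reduction modulo $s^{-1}\mathfrak L$.

\smallskip
\emph{Step 2: Selmer classes lift.} Let $T$ be a direct sum of stable lattices in the $V_i$.
Let $R=\cO[\bZ/p^N\bZ]$, and let $G_M$ act on $\mathbf T=T\otimes R$ diagonally through
$\kappa$. Consider
\[
C={\rm Cone}\Bigl(R\Gamma(G_{M,\Sigma\cup\{w\mid\ell\}},\mathbf T)\longrightarrow
\bigoplus_{w\in\overline\Sigma_p}R\Gamma(M_w,\mathbf T)\Bigr)[-1].
\]
This is a perfect complex over the local ring $R$, and it commutes with base change. Its
Euler characteristic is zero. Over the residue field its $H^0$ vanishes, and so does its
$H^3$, by Poitou--Tate duality and because $\Sigma_p\neq\emptyset$. So $C$ is represented by
a square matrix $A:R^m\to R^m$ in degrees $1$ and $2$.

For a character $\eta$ of $\bZ/p^N\bZ$, the corank of $A(\eta)$ is
$\sum_ir(V_i\otimes\eta)\geqslant\rho$. Since $R$ is reduced, all minors of $A$ of size
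$m-\rho+1$ vanish. Changing bases over $\cO$, we may write $A=\mat{A_1}{A_2}{A_3}{A_4}$, with
$A_1$ of size $m-\rho$ and $A(1)={\rm diag}(A_1(1),0)$. For $v\in\cO^\rho$, the vector
\[
\bigl(-{\rm adj}(A_1)A_2v,\ \det(A_1)v\bigr)
\]
then lies in $\ker A$, and it specializes to $\det A_1(1)\cdot(0,v)$. So
$\det A_1(1)$ kills the cokernel of $H^1(C)\to H^1(C\otimes_R\cO)$.

The valuation of $\det A_1(1)$ is the length of the torsion of $H^2(C\otimes_R\cO)$. This is
bounded independently of $N$ and $\ell$. Indeed, adding the places above $\ell$ to $\Sigma$
changes the complex only by the finite groups $T/(s^{-1}{\rm Fr}\,s-\ell)T$. By $(*)$, their
orders are constant for ${\rm Fr}$ near $g$.

Now \eqref{eq:claim} is unchanged if $x$ and $y$ are multiplied by nonzero constants, and $u$
by their product. Using constants independent of $N$ and $\ell$, we may therefore assume the
following. The cochains $x,y,u$ are integral. The local trivializations of $x$ and $y$ are
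integral, including those at the places above $\ell$. Finally, the class of $x$ lifts to
$H^1(C)$.

Project a lift to the summand of $V_1$, and apply the map $R\to(\cO/p^N)[X]/(X^2)$ given by
$[a]\mapsto1+aX$. We obtain a cochain $x'$ modulo $p^N$ with
\[
dx'=-\kappa\cup x.
\]
At the places of $\overline\Sigma_p$, where $\kappa$ vanishes, $x'$ is a coboundary.

\smallskip
\emph{Step 3: reciprocity.} The cochain $z=x'\cup y-\kappa\cup u$ is a $2$-cocycle with
values in $(\cO/p^N)(1)$, so its local invariants add up to zero. At $w\in\Sigma$ we have
$\kappa=0$, and one of the cocycles $x',y$ is a coboundary. So the invariant there is zero.

At the place $s^{-1}\mathfrak L$ write $x=da$, with
$a=(\gamma-1)^{-1}x(\gamma)$ and $\gamma=s^{-1}{\rm Fr}\,s$. Then $x'-\kappa\cup a$ is a
cocycle and $y$ is a coboundary. Hence $z$ is cohomologous to
\[
\kappa\cup(a\cup y-u).
\]
Here $a\cup y-u$ is an unramified cocycle, whose value at $\gamma$ is $\beta(\gamma)$. By
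\eqref{eq:inertia} and the formula for the tame symbol, the invariant is
$\pm k_s\epsilon_p(s)\beta(\gamma)$, with a sign independent of $s$. Therefore
\[
\sum_sk_s\,\epsilon_p(s)\,\beta(s^{-1}{\rm Fr}\,s)\equiv0\pmod{p^N}.
\]
Letting $N\to\infty$ and ${\rm Fr}\to g$, we obtain \eqref{eq:claim}.

\smallskip
\emph{Step 4: commutators.} Let $\mathcal G\subset G_{B(\mu_{p^\infty})}$ be the subgroup
acting trivially on all the $\Ind_M^\bQ V_i$. It is normal in $G_\bQ$. The restrictions of
$x$ and $y$ to $\mathcal G$ are homomorphisms. For $h_1,h_2\in\mathcal G$ and $h=[h_1,h_2]$,
we have $x(h)=y(h)=0$, and the equation $du=x\cup y$ gives
\[
u(h)=\langle x(h_2),y(h_1)\rangle-\langle x(h_1),y(h_2)\rangle,\qquad
\beta(\gamma h)=\beta(\gamma)-u(h).
\]
Since $B_\infty/B(\mu_{p^\infty})$ is abelian, $h$ lies in $G_{B_\infty}$. So
\eqref{eq:claim} holds for both $g$ and $gh$. Write $x_s(h)=x(s^{-1}hs)$, and similarly
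$y_s$. Subtracting the two identities gives
\begin{equation}\label{eq:bilinear}
\sum_sk_s\,\epsilon_p(s)\bigl(\langle x_s(h_2),y_s(h_1)\rangle-
\langle x_s(h_1),y_s(h_2)\rangle\bigr)=0.
\end{equation}

Under Shapiro's lemma, $(x_s)_s$ and $(y_s)_s$ are the restrictions to $\mathcal G$ of
classes with values in $W$ and in $W^*(1)\simeq W$. By the choice of $x$ and $y$, these are
two independent elements of $H^1(\bQ,W)$. They stay independent on $\mathcal G$. Indeed,
$G_\bQ/\mathcal G$ is a compact $p$-adic Lie group whose Lie algebra is reductive, and acts
semisimply on $W$ with no invariants (as $W$ has weight $-1$), so that
$H^1(G_\bQ/\mathcal G,W)=0$.

Since $W$ is absolutely irreducible, it follows that the vectors $(x_s(h),y_s(h))_s$, for
$h\in\mathcal G$, span $\bigoplus_s(V\oplus V^*(1))$. The identity \eqref{eq:bilinear} is
bilinear, so it holds on this whole space. Looking at a single $s$ with $k_s\neq0$, we find
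that the pairing between $V$ and $V^*(1)$ is zero. This is absurd.
\end{proof}

\subsection{Parity}

We use the following result of Mazur--Rubin \cite[Thm.~1.4]{MR1} and Nekov\'a\v r \cite{Ne2}.

\begin{thm}\label{thm:MRN}
Let $\mathcal W,\mathcal W'$ be geometric $p$-adic representations of $G_F$, pure of weight
$-1$. Let $\mathcal M,\mathcal M'$ be stable lattices with perfect alternating pairings into
$\cO(1)$, whose reductions modulo $\varpi$ are identified compatibly with the pairings. Let
$\mathcal F_v,\mathcal F_v'\subseteq H^1(F_v,\mathcal M/\varpi)$ be the images of the
Bloch--Kato subgroups, and set $\delta_v=\dim\mathcal F_v/(\mathcal F_v\cap\mathcal F_v')$.
Then
\[
\dim H^1_f(F,\mathcal W)-\dim H^1_f(F,\mathcal W')\equiv\sum_v\delta_v\pmod2,
\]
and $(-1)^{\delta_v}=\epsilon_v(\mathcal W)/\epsilon_v(\mathcal W')$ for every finite
$v\nmid p$.
\end{thm}

The isomorphism $V^c\simeq V^*(1)$ is given by a pairing on $V$ with
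$\langle\gamma v,c\gamma c\,v'\rangle=\epsilon_p(\gamma)\langle v,v'\rangle$. When this
pairing is symmetric, it induces an alternating pairing on $\Ind_M^FV$. It is symmetric if
$V$ is absolutely irreducible of odd dimension. It is also symmetric for anticyclotomic
twists of the Tate module of an elliptic curve over $F$.

\begin{lem}\label{lem:parity}
Suppose that $V=V_\Pi$ satisfies {\rm (res)} and has a symmetric pairing. Let $\eta$ be
anticyclotomic of $p$-power order, and trivial on the decomposition groups above $p$. Then
\[
(-1)^{r(V\otimes\eta)}\epsilon(\Pi\eta)=(-1)^{r(V)}\epsilon(\Pi).
\]
\end{lem}

\begin{proof}
By (res), a stable lattice $T$ is unique up to homothety. So we may scale the pairing to be
perfect on $T$. Apply Theorem~\ref{thm:MRN} to $\Ind_M^FT$ and $\Ind_M^F(T\otimes\eta)$.
These are congruent, and they agree locally at the places above $p$ and $\infty$.
\end{proof}

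\section{Applications}

\subsection{Central zeros and Selmer groups}

The following is the totally definite, conjugate self-dual case of the main theorem of
\cite{Wan}.

\begin{thm}[Wan]\label{thm:Wan}
Let $\Pi$ be dominant and come from a definite unitary group. Let $p$ be an odd prime split
completely in $M$. Assume that $\Pi$ is unramified and ordinary above $p$, and that
{\rm (res)} holds. If $L(\Pi,\hf)=0$, then $\Sel(V_\Pi)\neq0$.
\end{thm}

In odd rank this yields the parity statement that we need.

\begin{prop}\label{prop:parity}
Let $n$ be odd, let $\xi$ be clean, and let $\Pi$ be dominant and satisfy {\rm (ord)},
{\rm (res)} and {\rm (irr)}. Then $(-1)^{r(V_{\Pi\xi^j})}=\epsilon(\Pi\xi^j)$ for all $j\gg0$.
\end{prop}

\begin{proof}
Replace $\Pi$ by $\Pi\xi^j$, with $j$ large enough for (irr) and Lemma~\ref{lem:star}.

Suppose first that $\epsilon(\Pi)=-1$. By Proposition~\ref{prop:lower} there is $\eta\in\cT$
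with $r(V_{\Pi\eta})\leqslant1$. By Lemma~\ref{lem:sign}(i) we have $\epsilon(\Pi\eta)=-1$,
so $L(\Pi\eta,\hf)=0$. Theorem~\ref{thm:Wan} then gives $r(V_{\Pi\eta})=1$, and
Lemma~\ref{lem:parity} shows that $r(V_\Pi)$ is odd.

Now suppose that $\epsilon(\Pi)=+1$. Enlarge $\Sigma$ so that it contains the places above
$2$ and those ramified over $F$, and so that the $\Sigma$-class group of $M$ is trivial.
Choose a prime $\mathfrak q$ of $F$, outside $\Sigma$, whose Frobenius in
\[
{\rm Gal}\bigl(M(\mu_p,(\cO_{M,\Sigma}^\times)^{1/p})/F\bigr)
\]
is a complex conjugation. Then $\mathfrak q$ is inert in $M$, its norm is $-1$ modulo $p$,
and all $\Sigma$-units of $M$ are $p$-th powers modulo $\mathfrak q$. So a character of order
$p$ of $(\cO_M/\mathfrak q)^\times$ defines a Hecke character $\eta$ of conductor
$\mathfrak q$ which is trivial at $\Sigma$. It satisfies $\eta^c=\eta^{-1}$ and has odd
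order, so it is anticyclotomic.

By Lemma~\ref{lem:sign}(ii), $\epsilon(\Pi\eta)=-1$. The first case applies to $\Pi\eta$, so
$r(V_{\Pi\eta})$ is odd. By Lemma~\ref{lem:parity}, $r(V_\Pi)$ is even.
\end{proof}

\subsection{Proof of Theorem B}

Suppose that (i) fails. Fix an odd prime $\ell_0$ split completely in $M$. Choose $m$ so that
$\xi^m$ is clean and its $\ell_0$-adic avatar has values in $1+\ell_0\bZ_{\ell_0}$.
Infinitely many counterexamples $j$ lie in one class $j_0$ modulo $m$. Replace $(\Pi,\xi)$ by
$(\Pi\xi^{j_0},\xi^m)$. By Lemma~\ref{lem:sign}(i), all the $\Pi\xi^j$ now have sign $+1$,
and infinitely many of them have a central zero.

For each measure $\mathscr L$ given by Proposition~\ref{prop:interp} at $\ell_0$, the
function $j\mapsto\int\widehat\xi^jd\mathscr L$ is an Iwasawa function with infinitely many
zeros. So it vanishes. Letting $\nu_0$ run over the powers of $\xi$, we find that
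$L(\Pi\xi^j,\hf)=0$ for all $j\geqslant0$. By Theorem~\ref{thm:spread},
\begin{equation}\label{eq:all}
L(\Pi\xi^j\eta,\hf)=0\qquad\textrm{for all $j\geqslant0$ and $\eta\in\cT$}.
\end{equation}

Take $j$ large. By Lemma~\ref{lem:star} and Proposition~\ref{prop:lower}, there is
$\eta\in\cT$ with $r(V_{\Pi\xi^j\eta})\leqslant1$. This rank is even, by
Proposition~\ref{prop:parity} and Lemmas \ref{lem:sign}(i) and \ref{lem:parity}. So it is
zero, and \eqref{eq:all} contradicts Theorem~\ref{thm:Wan}. This proves (i).

For (ii), choose a clean power $\xi^m$ whose $\ell$-adic avatar factors through $\Gamma$. By
(i) and Lemma~\ref{lem:sign}(i), there is $\nu_0=\xi^{mj}$ with $L(\Pi\nu_0,\hf)\neq0$. The
group $\Gamma\simeq\bZ_\ell$ is a quotient of $C_\ell$, and the measure of
Proposition~\ref{prop:interp} for $\nu_0$ has nonzero image on it. By Weierstrass preparation
this image kills only finitely many characters. Every $\nu$ as in (ii) with
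$L(\Pi\nu,\hf)=0$ is among them.\qed

\subsection{Proof of the Corollary}

We first record a criterion for (irr).

\begin{lem}\label{lem:irr}
If $\xi$ is primitive and $V_\Pi$ is absolutely irreducible on every open subgroup of $G_M$,
then {\rm (irr)} holds.
\end{lem}

\begin{proof}
Primitivity says that the $2d$ conjugates of the $p$-adic avatar of $\xi$ have pairwise
distinct systems of Hodge--Tate weights. For $j\gg0$, the same is then true of the
determinants of the conjugates of $V_{\Pi\xi^j\eta}$. So these conjugates are irreducible
and pairwise non-isomorphic on every open subgroup, and Mackey's criterion applies.
\end{proof}

Let $\Pi$ be the base change to $M$ of the unitary cuspidal representation attached to
${\rm Sym}^{2m}E$ by Newton--Thorne \cite{NT}, twisted by $\lambda^{2m+1}$. It is dominant,
and $\xi=\lambda^2$ is primitive. By Serre's theorems on Galois images and on ordinary
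primes, (ord) and (res) hold for a set of relative density one among the primes $p$ split
completely in $M$, and Lemma~\ref{lem:irr} applies. The Corollary now follows from
Theorem~B(i).\qed

\subsection{Proof of Theorem A}

We pass to a field of even degree, in order to have a definite unitary group. Choose a
totally real quadratic extension $F'/F$ in which the places above $\ell$ and the bad places
of $E$ split. Set $M'=MF'$, with the CM type induced by $\Phi$. Let $E_1=E$, and let $E_2$ be
the twist of $E$ by $F'$. Comparing local signs gives $\epsilon(E_2/M)=\epsilon(E_1/M)=(-1)^d$.

Let $\Pi'$ be the cuspidal representation of $\GL_2(\bA_{M'})$ attached to $E$. We pull back
characters from $M$ to $M'$ without changing notation. Then
\begin{equation}\label{eq:product}
L(\Pi'\nu,\hf)=L(E_1/M,\nu,1)\,L(E_2/M,\nu,1).
\end{equation}
If $\nu$ has positive weight, then $\Pi'\nu$ is dominant. It comes from a definite unitary
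group, by the Jacquet--Langlands correspondence for the quaternion algebra over $F'$ ramified
exactly at the infinite places.

By Serre's theorems, we may choose an odd prime $p$ split completely in $M'$ with the
following properties. The module $E[p]$ is absolutely irreducible over $M'$. At every
$v\mid p$, both $E_i$ have good ordinary reduction and $E_i(F_v)[p]=0$. Replacing $\xi$ by a
power does not change $\Gamma$. So we may assume that $\xi$ is clean, that its $\ell$-adic
avatar factors through $\Gamma$, and that its $p$-adic avatar $\xi_p$ is trivial modulo
$\varpi$. In Section~\ref{sec:Sel} take $B\supseteq M'$. For a large $j$, set
$V_i=V_pE_i\otimes\xi_p^j$.

\smallskip
\emph{Irreducibility.} The representations $\Ind_M^\bQ(V_i\otimes\eta)$, for $\eta$ of finite
order, are absolutely irreducible. If $\xi$ is primitive, this is Lemma~\ref{lem:irr}.
Otherwise, suppose that two conjugates of $V_i\otimes\eta$ are isomorphic on an open
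subgroup. Taking determinants, the corresponding conjugates of $\xi_p$ agree on an open
subgroup. By Faltings' theorem, the corresponding conjugates of $E$ are then isogenous over
$\overline{\bQ}$. So the two embeddings of $M$ agree on $F$. They cannot differ by $c$, since
$\xi_p^c=\xi_p^{-1}$ has infinite order. Hence they are equal, and Mackey's criterion applies.

\smallskip
\emph{Parity.} Apply Theorem~\ref{thm:MRN} to the inductions from $M$ to $F$ of
$T_pE_i\otimes\xi_p^j$ and of $T_pE_i$. Since $\xi$ is clean, their root numbers agree at all
finite $v\nmid p$. For $v\mid p$, the residual cohomology is $\mathcal H\oplus\mathcal H$,
with $\mathcal H=H^1(F_v,E_i[p])$ of dimension $2$. The two local conditions are
$\mathcal H\oplus0$ and $\mathcal H_f\oplus\mathcal H_f$, where $\mathcal H_f$ is a line. So
$\delta_v=1$, and
\[
r(V_i)\equiv\dim H^1_f(M,V_pE_i)+d\pmod 2.
\]
The $p$-parity conjecture is known for elliptic curves without complex multiplication over
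totally real fields \cite{Ne1}. Apply it to $E_i$ and to its twist by $M/F$. Since
$\epsilon(E_i/M)=(-1)^d$, it gives $\dim H^1_f(M,V_pE_i)\equiv d\pmod2$. Thus $r(V_i)$ is even.

\smallskip
\emph{Conclusion.} By Lemma~\ref{lem:star} and Proposition~\ref{prop:lower}, there is
$\eta\in\cT$ with $r(V_i\otimes\eta)\leqslant1$ for $i=1,2$. By Lemmas \ref{lem:sign}(i) and
\ref{lem:parity}, both ranks are even, hence zero. By Shapiro's lemma, the Selmer group of
$\Pi'\xi^j\eta$ over $M'$ is then zero. So $L(\Pi'\xi^j\eta,\hf)\neq0$, by
Theorem~\ref{thm:Wan}. Now Theorem~\ref{thm:spread}, applied over $M'$ to $\Pi'\xi$, shows
that $L(\Pi'\xi^{j'},\hf)\neq0$ for some $j'\geqslant1$.

The weights of the anticyclotomic characters whose avatars factor through $\Gamma$ form a
cyclic subgroup of $\bQ k$. Let $\nu_1$ be such a character of smallest positive weight.
Every $\nu$ in Theorem~A is then $\nu_1\nu'$, with $\nu'$ of weight $\geqslant0$. Apply
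Proposition~\ref{prop:interp} over $M'$ to $\Pi'\nu_1$ and $\nu_0=\xi^{j'}\nu_1^{-1}$. The
resulting measure has nonzero image on $\Gamma$, so it kills only finitely many characters of
$\Gamma$. Hence $L(\Pi'\nu,\hf)\neq0$ for all but finitely many $\nu$, and Theorem~A follows
from \eqref{eq:product}.\qed

\end{document}
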